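\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\dist}{dist}

\title[Ground states of a planar spin glass]{Joins, loop contraction and the uniqueness of ground states in a planar spin glass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Edwards--Anderson spin glass on $\Z^2$ with two-sided exponential couplings has almost surely exactly one pair of ground states. The result covers all ground states, including those produced by boundary conditions that depend on the couplings. The proof identifies the law of the dual solution of the associated matching problem.
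\end{abstract}

\maketitle

\section{Introduction}

Let $(J_{xy})$ be independent random variables with a common continuous symmetric law, indexed by the edges of $\Z^2$. A configuration $\sigma\in\{\pm1\}^{\Z^2}$ is a \emph{ground state} of the Edwards--Anderson model \cite{EA} if
\[
\sum_{x\in A,\ y\notin A,\ x\sim y}J_{xy}\sigma_x\sigma_y\ge0\qquad\text{for every finite }A\subset\Z^2 .
\]
Ground states exist by compactness and come in pairs $\pm\sigma$. It is a long-standing conjecture that there is only one pair, see \cite{NS,AD}. We prove it for the two-sided exponential law.

\begin{Thm}\label{main}
If the couplings have density $\frac12e^{-|t|}$, then almost surely there are exactly two ground states on $\Z^2$.
\end{Thm}

This follows at once from its finite-volume form.

\begin{Thm}[insensitivity to all boundary conditions]\label{finite}
Fix an edge $xy$. For the same couplings, with probability tending to $1$ as $r\to\infty$, the value of $\sigma_x\sigma_y$ in the energy minimizer on $[-r,r]^2$ is the same for all boundary conditions.
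\end{Thm}

\subsection{The number of ground states}
Most rigorous work concerns metastates, which record limits of minimizers whose boundary conditions are chosen independently of $J$. Newman and Stein \cite{NS} showed that two ground states drawn from periodic metastates on $\Z^2$ differ by at most one domain wall; see \cite{NS2} for their recent work on the stability of such states. On the half-plane, Arguin, Damron, Newman and Stein \cite{ADNS} proved uniqueness in the metastate sense, and Arguin and Damron \cite{AD} proved that the total number of ground states is two or infinite. These results leave open the existence of ground states that no metastate sees, for instance ones separated by domain walls of density zero. For positive couplings the analogous question is the absence of bigeodesics in first-passage percolation, for which a proof appears in the preprint \cite{OA}.

\subsection{Joins and their dual trees}
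On the dual lattice, the unsatisfied edges of a configuration form a \emph{$T$-join}: their vertices of odd degree are the set $T$ of frustrated plaquettes. Minimizing the energy means minimizing the length of this join for the edge lengths $w=|J|$, see \cite{BMRU}. Minimality is certified by the components of the level sets of a $1$-Lipschitz function. This form of the Edmonds--Johnson duality \cite{EJ} is due to Seb\H o \cite{Se}; a version in metric spaces is the calibration modulo $2$ of Petrache and Z\"ust \cite{PZ}.

In Section~\ref{joins} we show that for exponential lengths the certificate has the law of the output of the Chu--Liu--Edmonds--Bock algorithm \cite{Ed} on independent arc weights. It can therefore be explored by the loop-contracting random walk of Ray and Sen \cite{RS}. We study that walk in the plane in Section~\ref{plane}.

\subsection{The excess of a family of walls}
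In Section~\ref{proofs} we compare an arbitrary ground state in a box of size $r$ with a reference one. The \emph{excess} of the walls between them measures how far each certificate is from certifying the other state. We show that $k$ walls have excess at most about $k/d(r/k)$, where $d$ is a capacity which grows polynomially. If $k$ is at least a small power of $r$, we show that the walls cannot fit into the part of the certificate which this bound allows. If $k$ is smaller, the excess tends to zero, and this keeps the walls away from any fixed edge.

\section{Joins and loop contraction}\label{joins}

\subsection{Blocks and traces}
Let $G=(V,E)$ be $\Z^2$ or a finite connected loopless multigraph. Replace each edge by two opposite arcs, with independent $\mathrm{Exp}(1)$ weights $x_a$. Write $\partial B$ for the set of arcs leaving $B\subset V$.

\emph{Blocks} are defined recursively. Every vertex is a block. If $B\ne V$ is a block, the \emph{residual weight} of $a\in\partial B$ is $x_a-\sum y_{B'}$, summed over the blocks $B'\subsetneq B$ with $a\in\partial B'$. The least residual weight is called $y_B$, and the arc attaining it is the \emph{exit arc} of $B$. If the exit arcs of disjoint blocks $B_1,\dots,B_k$ join them in a cycle, their union is a block. Its \emph{children} are the $B_i$ and its \emph{links} are these $k$ arcs.

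Distinct cycles present at the same time are disjoint. Hence the order of the contractions is irrelevant, and any two blocks are nested or disjoint (see \cite{RS}). Whether $B$ is a block, and everything inside it, depends only on the arcs with tail in $B$. By lack of memory, when exit arcs are revealed one at a time, the exit arc of $B$ is uniform in $\partial B$, the number $y_B$ is exponential with rate $|\partial B|$, and the remaining residual weights are again independent $\mathrm{Exp}(1)$.

The \emph{trace} from $v$ maintains a chain of blocks, initially $\{v\}$, and follows the exit arc of the last one. A new vertex is appended to the chain, and a cycle is contracted. A trace which enters a block visits all of it and then leaves by its exit arc. The \emph{$L$-trace} is the trace stopped when it closes a cycle of diameter greater than $L$.

A given outcome of a trace stopped on hitting a set has probability $\prod|\partial B|^{-1}$, the product being over all its blocks. Reversing every arc preserves this product; we call this \emph{reversal}. For disjoint $A,A'$ with $V\setminus(A\cup A')$ finite, put
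\[
\cp(A,A')=\sum_{a\in\partial A}\P(\text{the trace from the head of $a$ hits $A'$ before $A$}).
\]
By reversal $\cp$ is symmetric. It is monotone and subadditive in $A'$, hence in both arguments.

In the \emph{growth} $(Z_s)_{s\ge0}$ from a set $Z_0$, each unused arc with tail in $Z_s$ rings at rate one, when its residual weight has elapsed. We then add the trace from its head, stopped on hitting $Z_s$. This possibly empty trace, with its two ends, is an \emph{ear}, and the tail of the arc is its \emph{source}. The growth hits $A'$ at rate $\cp(Z_s,A')$. The blocks containing a given block $B$, with time measured by the sum of their $y$'s, form the growth from $B$.

\subsection{The law of the dual solution}
Let $G$ be finite, so that $V$ is a block. Define heights, up to an additive constant, by $H(\text{parent of }B)=H(B)+y_B$. Put $h(v)=H(\{v\})$, and let $H(u,v)$ be the height of the smallest block containing $u$ and $v$. For an edge $e=uv$ set
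\[
\Delta_e=2H(u,v)-h(u)-h(v),\qquad\text{so that}\qquad\sum_e\Delta_e=\sum_By_B|\partial B|.
\]
In each cycle, independently, mark a uniformly chosen odd set of links as \emph{high} and the others as \emph{low}. A high link on $e$ gets length $\Delta_e$ and a low one gets length $|h(u)-h(v)|$. Let $\Pi_e$ consist of the lengths of the links on $e$ and of an independent unit Poisson process on $(\Delta_e,\infty)$, and put $w_e=\min\Pi_e$. Let $T^*$ be the set of vertices joined to lower vertices by an even number of low links.

We view $G$ as a metric graph with lengths $w$. Extend $h$ to a function $\varphi$ with slope $\pm1$ and a single maximum on each edge.

\begin{Prop}\label{law}
The following hold.
\begin{enumerate}
\item The $w_e$ are independent $\mathrm{Exp}(1)$, and $T^*$ is an independent uniform odd subset of $V$.
\item Let $F_p$ be the shortest $(T^*\triangle\{p\})$-join. For all but finitely many $s$, it meets the boundary of a component $U$ of $\{\varphi\le s\}$ in exactly one point if $p\notin U$, and not at all if $p\in U$.
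\item If $B$ is maximal among the blocks of height at most $s$, then a simple path in $\{\varphi\le s\}$ with both ends in $B$ has all its vertices in $B$. The same holds for a cycle meeting $B$.
\end{enumerate}
\end{Prop}

\begin{proof}
\textbf{Step 1.} \emph{The sublevel sets.} Regard each $t\in\Pi_{uv}$ as an edge of length $t$, with peak $(t+h(u)+h(v))/2$. The peak equals $\max(h(u),h(v))$ for a low link, equals $H(u,v)$ for a high link, and exceeds $H(u,v)$ otherwise. Let $G_s$ consist of the vertices of height at most $s$ and the edges of peak at most $s$. Its components correspond to those of $\{\varphi\le s\}$.

Each block of height at most $s$ is $2$-edge-connected in $G_s$. The edges between the maximal such blocks are low links. They form a forest on these blocks, since a cycle among them would contain all the links of the largest block involved, including a high one. So the maximal blocks are the $2$-edge-connected components of $G_s$, which proves (3).

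\textbf{Step 2.} \emph{The joins.} For a component $K$ and $v\in K$ we construct an edge set $F^K_v$. By Step 1, components change in two ways as $s$ increases.

At $s=h(z)$, the vertex $z$ is attached by low links $zu_i$ to distinct components $K_1,\dots,K_m$, where $m\ge0$. We take $F_v^{K_i}$ if $v\in K_i$, and $F^{K_i}_{u_i}\cup\{zu_i\}$ for every other $i$.

At $s=H(B)$, the high links of $B$ join an odd number of components $K_0,\dots,K_{2m}$ in a cycle. Number them so that $v\in K_0$, and call $K_0$ \emph{exposed}. We take $F_v^{K_0}$, the high links $K_1K_2,K_3K_4,\dots$, and the sets $F^{K_i}_u$ at the ends $u$ of these links.

By induction $|T^*\cap K|$ is odd, $F^K_v$ is a $((T^*\cap K)\triangle\{v\})$-join, and $F_v^V$ has the property in (2). Every $(T^*\triangle\{p\})$-join meets $\partial U$ when $p\notin U$, by parity. Its length is the integral over $s$ of its number of points at level $s$. This gives a lower bound of the form $\mathrm{const}+\varphi(p)$, with equality exactly under (2). Thus $F_v=F_v^V$. If $p$ lies on the part of an edge rising from $v$, then $F_v\triangle[v,p]$ attains the bound.

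\textbf{Step 3.} \emph{The law.} Now let $(\Pi_e)$ be independent unit Poisson processes and let $T^*$ be an independent uniform odd set. A \emph{certificate} is a choice of blocks, links, marks and $y$'s which could have produced $(\Pi,T^*)$. By Step 2 the pair $(\Pi,T^*)$ determines $h$. By Step 1 it then determines the certificate up to reversing each of its $q$ cycles. So there are $0$ or $2^q$ certificates.

Fix the blocks, links and marks. The map from $(y_B)$ to the lengths of the links has Jacobian $2^q$. Indeed it is block triangular, and each cycle contributes a cyclic system of sums and differences with an odd number of sums, whose determinant is $\pm2$. There are $2^{|V|-1}$ markings, and the required $T^*$ has probability $2^{1-|V|}$. By the Mecke formula, certificates counted with weight $2^{-q}$ therefore have intensity $\exp(-\sum_e\Delta_e)\,dy$, with uniform marks and with the remaining points Poisson above $\Delta_e$. This is the law of our construction, whose density is $\prod_Be^{-y_B|\partial B|}$. Its total mass is one. So a certificate exists almost surely, and the two laws of $(\Pi,T^*)$ agree.
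\end{proof}

In particular, for almost every $w$ a function $\varphi$ as in (2) exists for \emph{every} odd set $T^*$.

Fix a root $o$ and put $F=F_o$. For a walk $P$ let $\psi(P)$ be its length off $F$ minus its length on $F$, counted with multiplicity. Cycles have $\psi\ge0$. Suppose $p\in U$ and $o\notin U$, and let $f$ be the point of $F$ on $\partial U$. Applying (2) to $(F_p\triangle F)\cap U$ and discarding cycles, we find that
\begin{equation}\label{tight}
\text{$U$ contains a path from $p$ to $f$ with }\psi\le\varphi(p)-s .
\end{equation}
Moreover $o$ lies in the component of the complement of $U$ adjacent to $f$, since $F_p\triangle F$ joins $p$ to $o$.

\section{Traces in the plane}\label{plane}

From now on $r$ is large and all scales are at most polynomial in $r$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(r^{-N})$ for every $N$. We take polynomial union bounds without comment. We write $a\lesssim b$ if, for every $\delta>0$, we have $a\le r^\delta b$ for large $r$. The letters $c,C$ denote positive constants which may change from line to line. The disc of radius $\ell$ around $x$ is $D_\ell(x)$, and $D_\ell=D_\ell(0)$.

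\subsection{Traps}
The trace from $u$ \emph{follows} the segment $[u,u+z]$ with precision $\eta$ if, up to some time, its blocks have diameter at most $\eta|z|$ and its successive vertices lie within $\eta|z|$ of points $u+s_iz$, with $s_i$ nondecreasing from $0$ to $1$.

\begin{Lem}\label{tube}
For every $\eta>0$ there are $c,C$ such that, for all large $\ell$, there is $z$ with $\ell\le|z|\le C\ell$ for which the trace from $0$ follows $[0,z]$ with probability at least $c$.
\end{Lem}

\begin{proof}
Put $R=100\ell$ and run the trace from $0$ to its first vertex $e$ with $|e|\ge R$. It contains a path in $D_{\ell+1}(e)$ from $e$ to $e+b$, with $|b|\ge\ell$. By pigeonhole there are $e_0,b_0$ such that, with probability at least $c$, the vectors $e,b$ are within $\ell/10$ of $e_0,b_0$.

Let $U$ be connected of diameter at least $2\ell$, and let $u\in U$. Then $U$ contains a path in $D_{\ell+1}(u)$ from $u$ to $u+a$, with $|a|\ge\ell$. For $g$ either the identity or the quarter turn, $|\det(a,gb)|\ge\ell^2/2$ for all $b$ as above. Two lattice paths with displacements $a,b'$ meet for at least $|\det(a,b')|$ lattice translations of the second, because in $\R^2/(\Z a+\Z b')$ they become loops which must intersect. So if we choose $g$ and then $u'\in D_{4\ell}(u-ge_0)$ uniformly, with probability at least $c$ the trace from $u'$ hits $U$ within distance $R+1$.

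Start from a segment $U_0\ni u_0$ and repeat this $K$ times. That is, let $S_j$ be the trace from $u_j$ stopped at $U_{j-1}$, and put $U_j=U_{j-1}\cup S_j$. For some deterministic sequence $(u_j)$, all steps succeed with probability at least $c^K$.

Each step $u_j-u_{j-1}$ has length at most $2R$ and advances by at least $R/2$ in one fixed direction. Lipschitz curves have points of differentiability. By compactness, for $K=K(\eta)$ large there are $i<k$ with $k-i\ge100/\eta$ such that $(u_j)_{i\le j\le k}$ is within $\eta(k-i)R/10$ of its affine interpolation. The trace from $u_k$ runs through the sets $S_j$ in decreasing order of $j$, with jumps of at most $5$, and forms blocks only inside them. Hence it follows $[u_k,u_i]$.
\end{proof}

A \emph{trap} is a finite set, partitioned into blocks whose exit arcs stay in the set and contain exactly one cycle. A trace which enters a trap stays in it until it has closed this cycle. The trap \emph{surrounds} a disc if the resulting block contains a circuit around it. Given $\eta$ and $z$, a \emph{square block} is a block whose children have diameter at most $\eta|z|$ and go once, in order up to errors $O(\eta|z|)$, around a given square with sides $z/2$ and $z^\perp/2$.

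\begin{Lem}\label{trap}
For small $\eta$ and $z$ as in Lemma~\ref{tube}, a square block exists with probability at least $c(\eta)$. Moreover there is $\kappa_0$ such that, for all $\ell\ge1$, one can explore $D_{\kappa_0\ell}\setminus D_\ell$ vertex by vertex so that, with probability at least $c$, the explored set is a trap surrounding $D_\ell$.
\end{Lem}

\begin{proof}
In the coordinates $z,z^\perp$ let $\sigma_1(s)=(s-\frac12,-\frac14)$ for $s\in[0,1]$, and let $\sigma_2,\sigma_3,\sigma_4$ be its successive quarter turns. Then $\sigma_i(\frac34)=\sigma_{i+1}(\frac14)$. The trace from $\sigma_i(0)$ follows $\sigma_i$ with probability $p\ge c$.

First run each trace to the middle of its segment, giving up if it deviates, and call the explored set $E_i$. The four explorations use disjoint regions. With probability at least $(p/2)^4$, each trace now has conditional probability at least $p/2$ of following its whole segment.

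Then continue trace $i$ near the second half of $\sigma_i$, until it hits $E_{i+1}$ or deviates. These continuations use disjoint sets of new vertices. By planarity, a trace which follows $\sigma_i$ hits $E_{i+1}$. So with probability at least $(p/2)^8$ the explored set is a trap whose cycle forms a square block. For bounded $\ell$ the second assertion is trivial.
\end{proof}

\begin{Lem}[few contacts]\label{contacts}
Consider a trace stopped on hitting a fixed set $A$.
\begin{enumerate}
\item Suppose that $A$ contains a path from $D_\ell(x)$ to the complement of $Q=D_{\kappa_0\ell}(x)$, and that the trace has not yet entered $Q$. Given its past, the probability that it stops in $Q$ is at least $c$ times the probability that, ignoring $A\cap Q$, it reaches $D_\ell(x)$.
\item Fix $\delta>0$ and suppose that all components of $A$, except possibly one, have diameter at least $\ell r^\delta$. Then w.o.p.\ the points within distance $\ell$ of both $A$ and the trace are covered by $\lesssim1$ discs of radius $\ell$.
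\item W.o.p.\ an $L$-trace has diameter $\lesssim L$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Run the exploration of Lemma~\ref{trap} in an independent copy of the weights, and substitute these weights on the explored set. This preserves the law. If the exploration succeeds and the original trace reaches $D_\ell(x)$, then the new trace hits $A\cap Q$ or enters the trap. The cycle of the trap meets $A$.

(2) Fix $N$ and put $Q_i^j=D_{2\ell\kappa_0^j}(x_i)$ for $0\le j\le N$. Here the $x_i$ are the points of a grid for which $Q_i^0$ meets $A$, and the grid is sparse enough that the $Q_i^N$ are disjoint. Boundedly many grids suffice. Apart from boundedly many $i$, the set $A$ crosses all the annuli and the trace starts outside $Q_i^N$.

Divide time into rounds. If $Q_i^j$ is the largest disc around $x_i$ not entered at the start of a round, say that $i$ \emph{advances} when the trace enters $Q_i^{j-1}$. The round ends when $m$ indices have advanced. The trace stops in at most one $Q_i^N$, so by (1) the expected number of indices that would advance, were the round never ended, is at most $1/c$. Hence $N$ rounds are completed with probability at most $(cm)^{-N}$. Otherwise at most $Nm$ indices ever advance. Any other index loses at most one of its $N+1$ discs per round, so its $Q_i^0$ is not reached. Take $m$ to be a small power of $r$, and $N$ large.

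(3) A trap surrounding a disc of radius $L$ stops the $L$-trace, so the same argument applies with $\ell=L$ and without $A$.
\end{proof}

\subsection{The capacity of an annulus}
Put $\kappa=100\kappa_0$ and $d(\ell)=\cp(D_\ell,\Z^2\setminus D_{\kappa\ell})$ for $\ell\ge1$. For $\ell<1$ put $d(\ell)=d(1)$.

\begin{Prop}\label{cap}
The following hold.
\begin{enumerate}
\item $d(K\ell)\le CK^2d(\ell)$ for $K\ge3$.
\item Let $A$ contain a path from $D_\ell(p)$ to the complement of $D_{\kappa_0\ell}(p)$. Among the arcs entering $D_{\kappa\ell}(p)$ through a given quarter of its circle, the expected number whose trace hits $A$ before leaving the disc is at least $c\,d(\ell)$.
\item There is $\gamma\in(0,\frac12)$ with $d(\ell)\ge c\,\ell^\gamma$.
\item $d(\ell)\lesssim d(L)$ for $\ell\le L\le r$.
\end{enumerate}
\end{Prop}

The flux identity in the proof of (3) is a form of the time reversal for Dirichlet environments \cite{ST}. Combining it with an exploration that reveals few arcs is in the spirit of \cite{SS}.

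\begin{proof}
Part (1) follows by covering $D_{K\ell}$ with discs of radius $\ell$. Part (2) follows from rotation invariance and Lemma~\ref{contacts}(1).

\textbf{Proof of (3).} Let $X=D_\ell$, let $Y=\Z^2\setminus D_{\kappa\ell}$, and let $\Omega$ be the annulus between them. Take a unit flow $\theta$ from $X$ to $Y$ with $|\theta|\le C/\ell$, and give the weight of each arc $a$ the rate $1+\xi\theta_a$. Since $\theta$ is divergence free, a block $B\subset\Omega$ now exits by $a$ with probability $(1+\xi\theta_a)/|\partial B|$. Put
\[
t_\xi(A)=\sum_{a\in\partial X}(1+\xi\theta_a)\,\P_\xi(\text{the trace from the head of $a$ leaves $\Omega$ into $A$}).
\]
Then $t_\xi(X)+t_\xi(Y)=|\partial X|+\xi$, and $t_\xi(X)=t_{-\xi}(X)$ by reversal. So $t_\xi(Y)$ has derivative $1$ at $\xi=0$.

Whenever the trace forms a block, fill in the finite components of its complement which do not contain $X$. A step into such a hole leads back to the same block and does not change its outer boundary. So the filled trace is a Markov chain with the same transition rule and the same endpoint. Let $S$ be the sum of $\theta$ over its steps, including $a$. After the first step this sum is a martingale. Differentiating and using Cauchy--Schwarz,
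\[
1=\Big(\sum_a\E[S;\ \text{exit into }Y]\Big)^2\le d(\ell)\sum_b\theta_b^2\,v_b ,
\]
where $v_b=\sum_a\P(b\text{ is a step of the filled trace})$.

Reverse the history up to the step $b$. This gives a trace from the tail of $b$ to $X$, with the same probability. It contains every block which surrounds $b$ inside a disc contained in $\Omega$. If there is such a block, then $b$ had already been filled in. By Lemma~\ref{trap} in disjoint annuli, $v_b\le C(1+\dist(b,X\cup Y))^{-\gamma}$ for some small $\gamma>0$. Hence $\sum_b\theta_b^2v_b\le C\ell^{-\gamma}$.

\textbf{Proof of (4).} Fix $\delta>0$. By (1) and (3) it suffices to prove $d(\ell)\le r^{C\delta}d(L)$ when $\ell\le Lr^{-5\delta}$. Put $D=D_{\kappa L}$ and $\rho=\ell r^{2\delta}$.

\textbf{Step 1.} \emph{Triple faces.} Group the vertices of $D$ into \emph{basins} according to the arc by which their trace leaves $D$. Basins are connected. A face is \emph{triple} if its corners meet three basins. Three given basins share at most two faces, because $K_{3,3}$ is not planar.

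The expected number of triple faces in $D_{L/2}$ is $\gtrsim1$. To see this, group the vertices of $\Z^2$ by the cycle at which their $10\kappa L$-trace ends. By Lemma~\ref{contacts}(3) the groups have diameter $\lesssim L$. By Lebesgue's covering theorem, a square of larger side contains a face meeting three groups. By translation invariance, a given face therefore emits three disjoint traces of diameter $10\kappa L$ with probability $\gtrsim L^{-2}$.

\textbf{Step 2.} \emph{Attaching three quarter circles.} Condition on three disjoint traces $R_1,R_2,R_3$ from a face in $D_{L/2}$ to the outside of $D$. By Lemma~\ref{contacts}(2), some circle around the face, of radius between $\rho/2$ and $\rho$, has no point within $20\kappa\ell$ of two of them. On it choose $c_i$ at distance exactly $2\kappa\ell$ from $R_i$. Choose $p_i\in\lfloor\ell\rfloor\Z^2$ within $\ell$ of the point of $R_i$ nearest to $c_i$. The discs $D_{\kappa\ell}(p_i)$ are disjoint, and each meets only its own trace. Let $A_i$ be the quarter of the outer boundary of this disc which faces $c_i$, with its direction rounded to one of $100$ values. It avoids $R_i$.

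By (2), the expected number of triples of arcs from $A_1,A_2,A_3$ whose traces hit $R_1,R_2,R_3$ inside the discs is at least $c\,d(\ell)^3$. These traces then continue inside the $R_i$. So they are disjoint, and they leave $D$ without returning to their $A_i$. They determine the three basins. By Step 1,
\[
d(\ell)^3\lesssim\sum_{(A_i)}\ \sum_{a_i\in\partial A_i}\P(\text{the three traces are disjoint and leave $D$ before hitting their $A_i$}).
\]
The outer sum is over triples of such quarter circles in $D_L$ at mutual distance at most $3\rho$.

\textbf{Step 3.} \emph{Reversal.} Disjoint traces have the same joint probability as independent ones. By reversal the last sum equals $\sum\E N$, over triples of arcs entering $D$. Here we run three independent traces from these arcs until they leave $D$, and $N$ counts the triples $(A_i)$ such that the traces hit the $A_i$ and are disjoint up to their hitting times.

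Of two such triples, one is hit at least as late as the other by two of the traces. So one triple is related in this way to at least $(N-1)/6$ others, through the same two traces. These two traces, stopped at that triple, are disjoint and both pass within $C\rho$ of all those others. At most $Cr^{12\delta}$ triples lie near a given point. Lemma~\ref{contacts}(2), applied to every initial segment of one trace, gives $N\le r^{C\delta}$ w.o.p. Finally $N=0$ unless all three traces reach $D_L$. Thus $d(\ell)^3\le r^{C\delta}d(L)^3$.
\end{proof}

By covering, monotonicity and (4), in any growth and for $\ell\le\rho\le r$,
\begin{equation}\label{rate}
\text{ears of diameter $\ge\ell$ with source in $D_{C\ell}(x)$ occur at rate }\lesssim d(\rho).
\end{equation}

\subsection{Coloured growth}
Colour $Z_0$ and give the new vertices of each ear the colour of its source. A \emph{line of descent} is a sequence of ears, each having its source among the new vertices of the previous one.

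\begin{Lem}\label{growth}
Fix $\delta>0$ and let $\tau d(\rho)\le r^{-\delta}$. Suppose that $Z_0$ is connected, or that its components have diameter at least $\rho r^\delta$. Let $\Omega$ be covered by $n$ discs of radius $\rho$. Suppose that, for each $\ell\le\rho$, the points within $\ell$ of two colours are covered by $n$ discs of radius $\ell$. Stop the growth at time $\tau$, or just before the first ear which leaves $\Omega$ or has diameter greater than $\rho$.
\begin{enumerate}
\item The probability that a line of descent enters $D_\ell(x)$ from outside $D_{3\ell/2}(x)$ is $\lesssim\tau d(\rho)$. W.o.p.\ all lines of descent have diameter $\lesssim\rho$.
\item The expected final number of edges joining different colours is $\lesssim n$. The expected number of ears whose ends have different colours is $\lesssim n\tau d(\rho)$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Let $p(\ell)$ be the supremum of this probability over all $x$ and all initial sets. A crossing either uses an ear of diameter at least $\ell/100$, or makes two successive crossings at scale $\ell/100$, near two of boundedly many points. By \eqref{rate} and the strong Markov property,
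\[
p(\ell)\le r^{o(1)}\tau d(\rho)+Cp(\ell/100)^2 .
\]
Also $p(\ell)\le C\tau$ for bounded $\ell$. The first claim follows by induction. A line of diameter $Cj\rho$ makes $j$ successive crossings at scale $10\rho$. From a given starting point this has probability at most $(Cp(10\rho))^j$, which gives the second claim.

(2) For dyadic $\ell\le100\rho$, let $N_\ell$ count the points $x$ of an $\ell/4$-net for which $D_\ell(x)$ finally contains two colours. Put $N=\sum N_\ell$. Note that $N_\ell\le Cn$ for $\ell\ge\rho/8$. Call an ear of diameter $\Delta$ \emph{active} if, when it occurs, another colour lies within $10\Delta$ of its source. Ears whose ends have different colours are active. By \eqref{rate}, the number $X$ of active ears satisfies $\E X\lesssim\tau d(\rho)\,\E N$.

For $x$ counted by $N_\ell$, consider the first time at which $D_{2\ell}(x)$ contains two colours. If $D_{3\ell/2}(x)$ then contains at most one, a later crossing as in (1) is needed. Such points contribute $\lesssim\tau d(\rho)\,\E N_{4\ell}$ in expectation. Otherwise this time is zero, which accounts for $Cn$ points, or an ear has just come from outside $D_{2\ell}(x)$ into $D_{3\ell/2}(x)$, where another colour was present. That ear is active. By Lemma~\ref{contacts}(2) it accounts for $\lesssim1$ points at each scale. Hence
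\[
\E N\lesssim n+\tau d(\rho)\,\E N+\E X\lesssim n+r^{-\delta}\,\E N .
\]
So $\E N\lesssim n$, and both claims follow.
\end{proof}

\section{Proof of the main theorems}\label{proofs}

\subsection{Walls, moats and excess}
We work on the dual lattice, identified with $\Z^2$. Let $\Lambda=[-r,r]^2$, and let $G$ be obtained by contracting the complement of $\Lambda$ to a vertex $o$. The frustrated plaquettes form a uniform subset of $\Lambda$, independent of $w=|J|$. Add $o$ if necessary to get an even set $T$, and let $F$ be the shortest $T$-join in $G$. We realize $(w,T\triangle\{o\})$ by Proposition~\ref{law}, with $\varphi(o)=0$, and define $\psi$ from $F$ as before. The largest block $B_s\ni o$ of height at most $s$ is the growth from $o$.

A \emph{competitor} is a $T$-join $F'$ of $G$ which cannot be shortened by switching along a cycle in $\Lambda$. Every energy minimizer on a slightly larger box, whatever its boundary condition, gives a competitor. The restriction of $F'$ to the graph induced by $\Lambda$ is a shortest join there. So it has a function $\varphi'$ as in Proposition~\ref{law}(2), for an arbitrary root. Almost surely $\Gamma=F\triangle F'$ has no cycle in $\Lambda$. We decompose it into edge-disjoint paths from $o$ to $o$, the \emph{walls}.

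A \emph{moat} of $\varphi$ at level $s$ is the common boundary of a component $U$ of $\{\varphi\le s\}$ and one component of the complement of $U$. Both of its sides are connected, so its points lie on a closed dual curve. Moats of $\varphi$ do not cross each other. Their \emph{mass} $dm$ is $ds$ times counting measure. Each has at most one point on $F$, called \emph{special}. We use the same terms for $\varphi'$, whose special points lie on $F'$. For either family,
\begin{equation}\label{coarea}
\psi(P)=\int n_m(P)\,dm ,
\end{equation}
where $n_m(P)$ counts the crossings of $m$ by $P$, with sign $-1$ on $F$ and $+1$ off $F$.

\begin{Def}[excess]
Let $\chi_m=1$ if $m$ has a special point on $\Gamma$, and $\chi_m=0$ otherwise. For a region $R$ put
\[
\ex(m,R)=\big(\#\{\text{non-special points of $m$ on }\Gamma\cap R\}-\chi_m\big)_+,\qquad g(R)=\int\ex(m,R)\,dm .
\]
The integral is over the moats of both $\varphi$ and $\varphi'$.
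\end{Def}

The function $g$ is superadditive. A moat of either family has at most $1+\ex(m,R)$ points on $F\cap R$.

\subsection{Closed walks of small energy}
Let $C_0$ be a large constant. A \emph{ring} at $(x,\lambda)$ is a cycle in $D_{C_0\lambda}(x)$ which surrounds $D_\lambda(x)$. A \emph{dumbbell} at $(x,\lambda)$ is a closed walk in $D_{C_0\lambda}(x)$ with three properties: it uses each edge at most twice; no subwalk of diameter at most $\lambda$ repeats an edge; and it traverses some path, whose ends are at distance at least $\lambda$, in both directions. We always assume that $D_{2C_0\lambda}(x)\subset\Lambda$ and that $\lambda$ is at least a fixed positive power of $r$.

\begin{Lem}\label{cheap}
Fix $\delta>0$ and put $\tau=r^{-\delta}/d(\lambda)$. With probability at least $r^{-C\delta}$ there is a ring at $(x,\lambda)$ with $\psi\le4\tau$. The same holds for dumbbells.
\end{Lem}

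\begin{proof}
In the coordinates $z,z^\perp$ fix four disjoint rectilinear routes outside the square of Lemma~\ref{trap}, each leaving a side and returning to it. Three lie side by side, and the fourth is nested around the first. Take $\eta$ small compared with this picture and $|z|$ comparable to a large multiple of $\lambda$. Place the picture so that $D_\lambda(x)$ lies well inside the region between the first route and the square.

\textbf{Step 1.} \emph{With probability at least $r^{-C\delta}$ there is a square block $B$ whose growth adds, by time $\tau$, ears $E_1,\dots,E_4$ along the routes, with all their ends in $B$.}

Distinct square blocks are disjoint, hence occur independently. So their number $N$ satisfies $\E N^2\le\E N+(\E N)^2$, while $\E N\ge c$. By the second moment method it suffices to prove the claim conditionally on a given square block $B$ and its sub-blocks.

For each route take a disc of small fixed radius $3a$, in units of $|z|$, centred on $B$ at its start. Let the route begin with a segment crossing this disc, parallel to the side of the square and at distance $a$ from it. Apply Lemma~\ref{tube} to the segments of the route, slightly prolonged, from last to first. With probability at least $c$ this reveals traces along them, each ending on the next and the last ending on $B$. A trace from $B$ which reaches the outer quarter of the circle must first meet the initial one of these. By Proposition~\ref{cap} and reversal,
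\[
\sum_{a_1,\dots,a_4\in\partial B}\P(\text{the traces $E_i$ from the $a_i$, stopped at $B$, run along the routes})\gtrsim d(\lambda)^4 .
\]

Fix the $a_i$ and condition only on the $E_i$. Give $B,E_1,\dots,E_4$ five colours. By Lemma~\ref{contacts}(2), Lemma~\ref{growth} applies to their union with $\rho=\eta|z|$ and $n\lesssim1$. Together with \eqref{rate}, it shows that with probability at least $\frac12$ the following hold until time $\tau$: all ears have diameter at most $\rho$, each colour spreads by $O(\rho)$, and no ear other than the arcs $a_i$ joins two colours. Independently, all four $a_i$ ring by time $\tau$ with probability at least $c\tau^4$.

On this event the growth from $B$ alone adds the $E_i$ by time $\tau$. Its other ears are among the small ones just described, those of colour $E_i$ being delayed. In particular the events for different $(a_i)$ are disjoint. Their total probability is $\gtrsim(\tau d(\lambda))^4$.

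\textbf{Step 2.} \emph{The marks on the ears.} With probability at least $c$ the first and last links of every $E_i$ are high. Let $K$ be the component of $\{\varphi\le H(B)\}$ containing $B$. Call $E_i$ \emph{good} if, when its cycle closes in the construction of $F$, the exposed component is the one containing $B$. Then the high links of $E_i$ lie alternately off and on $F$, starting and ending off $F$. Applying \eqref{tight} in the components between them gives a path along $E_i$, with both ends on $\partial K$ and with $\psi\le2\tau$.

If $E_i$ is not good, then $F$ enters $B$ through an end of $E_i$, and all earlier ears are good. So at most one ear is not good. In any case $F\cap K=F^K_u$ for some vertex $u$, which is attached in $K$ to a definite child $B_*$ of $B$. If an ear is not good, $B_*$ contains one of its ends. Neither $B_*$ nor the set of good ears depends on the marks of the links of $B$.

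\textbf{Step 3.} \emph{The marks on $B$.} Let $K_0\supset B_*,K_1,\dots,K_{2m}$ be the components which merge at level $H(B)$, in cyclic order. The links of $B$ are spread along the whole square. So with probability at least $c$ we can force high links at a few prescribed places, and prescribe the parity of the index of the component containing each end of an ear, for ends far from $B_*$.

One of the two nested ears is good and has both ends far from $B_*$. Put these ends in $K_i$ and $K_j$, with $0<i<j$, $i$ odd and $j$ even. By \eqref{tight} they are joined through $K_i,\dots,K_j$ by a path with $\psi\le0$. With the path along the ear this gives a ring with $\psi\le2\tau$.

Of the three adjacent ears, two are good and span arcs of the square far from $B_*$. Put their ends in $K_i,K_j$ and $K_{i'},K_{j'}$, where $0<i<j<i'<j'$, the first two indices are odd and the last two even. Let $f,f'$ be the points of $F$ on $\partial K_j,\partial K_{i'}$; we can force them to be far apart. Go from $f$ through $K_j$ to the first ear, along that ear to $K_i$, and through $K_i,\dots,K_j$ back to $f$. By \eqref{tight} this loop can be chosen with $\psi\le2\tau$. There is a similar loop at $f'$, and a path from $f$ to $f'$ with $\psi\le0$. The two loops and this path, taken in both directions, form a closed walk with $\psi\le4\tau$. Between two uses of an edge it goes around an ear, so it is a dumbbell.
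\end{proof}

The signed lengths, equal to $-w$ on $F$ and $w$ off $F$, have density proportional to $e^{-\sum|t_e|}$ on the convex cone where all cycles have nonnegative sum. The minimum $M$ of $\psi$ over a fixed class of walks is a concave function of them. Marginals of log-concave functions are log-concave \cite{Pr}, so
\begin{equation}\label{logc}
t\mapsto\P(M>t)\quad\text{is log-concave.}
\end{equation}
For rings $M>0$. Lemma~\ref{cheap} and \eqref{logc} give $\P(M>4j\tau)\le(1-r^{-C\delta})^j$. Hence \emph{w.o.p.\ there is a ring at every $(x,\lambda)$ with $\psi\lesssim1/d(\lambda)$.}

Put $Q=D_{100C_0^2\lambda}(x)$, assumed to lie in $D_{r/2}$, and let $Q'$ be the concentric disc of half the radius. A moat is \emph{short} if its curve has diameter less than $\lambda$. It is \emph{regular} if it is short and $\ex(m,Q)=0$. A regular moat meeting $Q'$ has at most one point on $F$. If it meets $\Gamma$, it does so in exactly two points, and one of them is on $F$.

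Let $\eps_0\lesssim1/d(\lambda)$ bound the energy of the best rings at scales comparable to $\lambda$, and put
\[
\eps=\eps_0+g(Q).
\]

\begin{Lem}\label{irregular}
The irregular moats meeting $Q'$ have mass $O(\eps)$. This remains true if each is weighted by its number of points on $F\cap Q$.
\end{Lem}

\begin{proof}
Short irregular moats have $\ex(m,Q)\ge1$. For the others, take $y\in Q'$ and the best rings $W_1,W_2$ at $(y,\lambda/4C_0)$ and $(y,\lambda/8C_0^2)$. They are disjoint. Every moat has $n_m(W_1)+n_m(W_2)\ge-2\ex(m,Q)$, since it crosses each ring an even number of times. A moat which is not short and meets $D_{\lambda/8C_0^2}(y)$ crosses each ring at least twice, so for it the sum is at least $2-2\ex(m,Q)$. By \eqref{coarea} such moats have mass $O(\eps)$. Boundedly many points $y$ suffice, and the weight is at most $1+\ex(m,Q)$.
\end{proof}

Let $W\subset Q'$ be a ring or a dumbbell at a scale at least $\lambda$. A \emph{visit} of $W$ to a regular moat is a maximal subwalk inside it. At most one end of a visit is on $F$. So the visit contributes $0$ to $n_m(W)$ if one end is on $F$, and $2$ otherwise.

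Taking $F'=F$, Lemma~\ref{irregular} now shows that w.o.p.\ all dumbbells have $\psi\ge-C\eps_0$. Together with Lemma~\ref{cheap} and \eqref{logc}, this shows that \emph{w.o.p.\ there is a dumbbell with $\psi\lesssim1/d(\lambda)$ at every such $(x,\lambda)$.} We enlarge $\eps_0$ to cover the best dumbbells too. These events do not involve $F'$.

\subsection{An upper bound for the excess}

\begin{Lem}\label{cut}
Let a wall pass through $x$. Following it from $x$ inside $Q$, one reaches a point $p$ such that the short moats which surround $p$ and have a special point have mass $O(\eps)$.
\end{Lem}

\begin{proof}
Take the best dumbbell at $(x,10C_0\lambda)$. Take also the best rings at scale $\lambda$ around boundedly many points, spaced at most $\lambda$ apart, leading from $x$ to a point of the dumbbell. Keep the rings whose interiors are maximal. They form a connected family which meets both the dumbbell and the wall.

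\textbf{Step 1.} \emph{Depths.} Discard the irregular moats meeting $Q'$, and the moats with a visit contributing $2$ for one of these walks. Call the others \emph{tight}. By \eqref{coarea} and Lemma~\ref{irregular}, the discarded moats have mass $O(\eps)$, even when weighted by their numbers of crossings with the walks. Let $\dep(p)$ and $\dep'(p)$ be the masses of the tight moats of $\varphi$ and of $\varphi'$ surrounding $p$.

Call $p$ \emph{shallow} if $\dep'(p)\le\eps$. Short moats of one family around a point are nested. So from any point of a walk $W$, in either direction, we reach a shallow point by a subwalk of diameter less than $\lambda$: go to the end of the visit to an almost outermost tight moat of $\varphi'$.

Orient $W$. Let $u$ be the version of $\dep$ in which a moat has sign $+$ if the current visit ends on $F$, and sign $-$ if it begins on $F$. Define $u'$ likewise. By \eqref{coarea}, on any subwalk $\psi$ equals the increment of $u$, and also that of $u'$, up to $O(\eps)$. Hence there is a constant $\pi_W$ with
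\[
u-u'=\pi_W+O(\eps)\quad\text{along }W .
\]
By the sentence after \eqref{tight}, $\varphi$ decreases as $W$ enters a tight moat of $\varphi$. So along $W$ we also have $\dep=\max_W\varphi-\varphi+O(\eps)$.

\textbf{Step 2.} \emph{An inequality at shallow points.} Choose a level $s<\max_W\varphi$, within $O(\eps)$ of the maximum, at which $W$ crosses no discarded moat of $\varphi$. Let $p\in W$ be shallow. If $\varphi(p)\ge s$, then $\dep(p)=O(\eps)$. Otherwise let $U$ be the component of $\{\varphi\le s\}$ containing $p$. The walk can cross $\partial U$ only on the moat with the special point $f$, so one end of the current visit is $f$. Let $\varsigma=\pm1$ be the direction along $W$ leading from $p$ to this end. We claim that
\begin{equation}\label{splice}
\dep(p)\le\varsigma\pi_W+O(\eps).
\end{equation}

Join $p$ to $f$ by the path of \eqref{tight}, which has $\psi\le-\dep(p)+O(\eps)$. Continue along $W$ in direction $\varsigma$ to a shallow point $z$, as in Step 1. Since $u(f)=O(\eps)$ and $u'(z)=O(\eps)$, this part has $\psi=\varsigma\pi_W+O(\eps)$. It does not re-enter $U$, since $W$ would then pass $f$ twice, or go all the way round a ring, within too small a diameter. So the concatenation repeats no segment. A regular moat of $\varphi'$ therefore has $n_m\ge0$ on it, unless it surrounds $p$ or $z$, in which case $n_m\ge-1$. Both points are shallow, so the total $\psi$ is at least $-O(\eps)$. This proves \eqref{splice}.

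\textbf{Step 3.} \emph{Conclusion.} Suppose that one shallow point of $W$ has $\dep=O(\eps)$. Then $\pi_W=O(\eps)$, and by \eqref{splice} every shallow point of $W$ has $\dep=O(\eps)$.

The dumbbell has such a point. Indeed, take a shallow point on the doubly traversed path, far from its ends. Its two passages have opposite $\varsigma$, and we add the two inequalities \eqref{splice}.

If two of our walks meet at $v$, they share a shallow point. This is either $v$, or the point on $F$ of an almost outermost tight moat of $\varphi'$ around $v$. So the property passes to all the rings. In the same way the wall shares a shallow point $p$ with a ring, because a wall which enters a regular moat uses its point on $F$. Then $\dep(p)+\dep'(p)=O(\eps)$, and the discarded moats add $O(\eps)$.
\end{proof}

Put $b=r/(100\log r)$.

\begin{Prop}\label{upper}
W.o.p.\ the following holds for every competitor and every $t\in[r/4,r/3]$. If at most $k$ walls meet $D_{t+b}$, where $k\ge1$, then $g(D_t)\lesssim k/d(r/k)$.
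\end{Prop}

\begin{proof}
On each wall meeting $D_t$ choose a cut point before its first entrance into $D_t$ and another after its last exit. Let $\Xi$ be the union of the segments between these points. Compute $\psi(\Xi)$ with the moats of $\varphi$ and $-\psi(\Xi)$ with those of $\varphi'$. In both cases the integrand is the number of non-special points on $\Xi$ minus the number of special ones. It is at least $\ex(m,D_t)$, unless $m$ meets $\Xi$ only in its special point. In that case it is $-1$, and $m$ separates two cut points. Adding the two formulas,
\begin{equation}\label{green}
g(D_t)\le\text{mass of the moats with a special point that separate two cut points}.
\end{equation}

Fix $\delta>0$. If $k\ge r^{1-2\delta}$, cut on the circuit bounding $[-r/2,r/2]^2$. The right side of \eqref{green} is at most twice the length of this circuit, which is $\lesssim r\le r^{C\delta}k/d(r/k)$.

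Otherwise put $\lambda=r^{1-\delta}/k$, $t_j=t+300C_0^2\lambda j$ and $R_j=D_{t_{j+1}}\setminus D_{t_j}$. Apply \eqref{green} to $D_{t_j}$, with cut points in $R_j$ given by Lemma~\ref{cut}. The short moats contribute at most $Ck(\eps_0+g(R_j))$. Any other separating moat meets one of $Cr/\lambda$ discs $Q'$ centred on the middle circle of $R_j$, whose discs $Q$ have bounded overlap, or one of the at most $2k$ discs $Q'$ used for the cut points. By Lemma~\ref{irregular} and superadditivity, $g_j=g(D_{t_j})$ satisfies
\[
g_j\le a+Ck(g_{j+1}-g_j),\qquad a=Cr^\delta k\,\eps_0 .
\]
We iterate, as in the hole-filling method \cite{Wi}, the inequality $g_j-a\le\frac{Ck}{Ck+1}(g_{j+1}-a)$. There are at least $kr^{\delta/2}$ indices with $t_{j+1}\le t+b$, and $g_j\lesssim r^2$. Hence $g_0\le a+r^{-10}\le r^{C\delta}k/d(r/k)$.
\end{proof}

\subsection{A lower bound for the excess}

\begin{Lem}\label{pay}
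Let $0\le s<s'$.
\begin{enumerate}
\item If $\Gamma\cap R$ contains $N$ edge-disjoint paths with ends in $B_s$, each having a vertex outside $B_{s'}$, then $g(R)\ge N(s'-s)$.
\item Let $\lambda=r^{1-\mu}$ with $0<\mu<1$. There is $s\lesssim r^\mu/d(\lambda)$ such that w.o.p.\ $B_s$ meets every path in $D_{r/2}$ of diameter at least $3C_0\lambda$.
\end{enumerate}
\end{Lem}

\begin{proof}
By Proposition~\ref{law}(3), at each level in $(s,s')$ each path in (1) crosses the boundary of the sublevel component of $o$. The moats on this boundary have no special point. This proves (1). By \eqref{coarea}, the same argument shows that a cycle $W$ meeting $B_s$ lies in $B_{s+\psi(W)}$.

For (2), take $\ell=C\lambda$ and a point $p$ at distance $\kappa\ell/2$ from the middle of a side of $\Lambda$. A quarter of the circle of $D_{\kappa\ell}(p)$ lies outside $\Lambda$. So the growth hits $D_\ell(p)$ at rate at least $d(\ell)/4$, and w.o.p.\ it has done so by a time $\lesssim1/d(\lambda)$. It is then connected to any path as in (2) by a chain of at most $Cr/\lambda$ intersecting rings, each with $\psi\lesssim1/d(\lambda)$.
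\end{proof}

\begin{Lem}\label{colour}
Fix $\delta>0$. Suppose that $r^\delta\le\rho_0$, that $\rho_0r^\delta\le\rho_1\le r^{1-\delta}$, and that
\[
r^\delta/d(\rho_1)\le\tau\le r^{-\delta}/d(\rho_0).
\]
With probability tending to one, $B_{\tau/2}\cap D_{r/2}$ has a colouring whose classes have diameter at most $C\rho_1$ and in which $\lesssim(r/\rho_0)^2$ edges join different colours.
\end{Lem}

\begin{proof}
\textbf{Step 1.} \emph{An auxiliary growth.} Run the $\rho_1$-traces from the points of a $\rho_0$-net of $\Lambda$, one after another. Stop each on hitting the complement of $\Lambda$ or an earlier trace. Let $Z_0$ be their union together with the complement of $\Lambda$. Its components have diameter at least $\rho_1$.

Split each final chain into pieces of consecutive blocks. The pieces have diameter at most $3\rho_1$ and, except for the last one, at least $\rho_1$. Give each piece, and the complement of $\Lambda$, its own colour. A piece is an initial part of the trace from its first vertex, and it avoids all earlier vertices. By Lemma~\ref{contacts}(2) it has $\lesssim1$ contacts with them at each scale up to $\rho=\rho_0r^{\delta/10}$. In particular a piece of diameter at least $\rho_1$ visits a square of the $\rho_0$-grid not visited before. So there are at most $C(r/\rho_0)^2$ pieces.

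Every point is within $\rho_0$ of $Z_0$. By Lemma~\ref{contacts}(2) again, w.o.p.\ every trace hits $Z_0$ before reaching diameter $\rho/2$. Lemma~\ref{growth} therefore applies up to time $\tau$, with $n\lesssim(r/\rho_0)^2$. With Markov's inequality it gives the required colouring of $Z_\tau$. It remains to show that $B_{\tau/2}\subset Z_\tau$.

\textbf{Step 2.} \emph{Large blocks have short lives.} Call a block of $G$ \emph{large} if it contains $o$ or has diameter greater than $\rho_1$, and \emph{small} otherwise. While the growth from a vertex $u$ has diameter in $[\ell,2\ell]$, it exceeds diameter $2\ell$ or hits $o$ at rate at least $c\,d(\ell/4\kappa_0)$, by Proposition~\ref{cap}(2) and reversal. Sum over dyadic $\ell\ge\rho_1$ and use Proposition~\ref{cap}(4). W.o.p., the numbers $y_B$ of the large blocks with $u\in B$ and $o\notin B$ have sum $\lesssim1/d(\rho_1)$, which is less than $\tau/2$.

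For $u\in B$ let $\age(u,B)$ be the sum of $y_{B'}$ over the large blocks with $u\in B'\subsetneq B$. We have shown that $\age(u,B_{\tau/2})\le\tau$.

\textbf{Step 3.} \emph{Comparison.} Let $\bar x_a$ be $x_a$ minus the $y$'s of all the small blocks which $a$ leaves. Let $\bar d(u)$ be the directed $\bar x$-distance from $Z_0$ to $u$, so that $Z_\tau=\{\bar d\le\tau\}$. We claim that for every large block $B$ and $u\in B$,
\[
\bar d(u)+\age(u,B)\le\max_{v\in B}\age(v,B).
\]
If all children of $B$ are small, then $B$ meets $Z_0$ by Step 1. It lies in $Z_0$, because $Z_0$ is closed under exit arcs of small blocks. Otherwise we use induction, which gives the claim for $u$ in a large child. If $u$ is in a small child, go back along the cycle to the preceding large child. Its exit arc $a$, with tail $v$, has $\bar x_a=\age(v,B)$, and from its head $u$ is reached at no cost. So $\bar d(u)\le\bar d(v)+\age(v,B)$, while $\age(u,B)=0$. This proves the claim, and with Step 2 it gives $B_{\tau/2}\subset Z_\tau$.
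\end{proof}

\subsection{Proof of Theorems~\ref{main} and~\ref{finite}}
The probability in Theorem~\ref{finite} is nondecreasing in $r$, so we may work along a subsequence. By Proposition~\ref{cap}(3), the function $d(r)r^{-\gamma/2}$ attains a new maximum at infinitely many $r$. Along a subsequence of these, Proposition~\ref{cap}(1) and (4) give a limit
\[
f(x)=\lim\frac{\log d(r^x)}{\log r},\qquad x\in[0,1].
\]
It is nondecreasing and $2$-Lipschitz, and $f(1)-f(x)\ge\gamma(1-x)/2$.

Fix an edge $e$, and suppose that $e\in\Gamma$ for some competitor. There are at most $Cr$ walls. By pigeonhole there is $t\in[r/4,r/3]$ such that $k\ge1$ walls meet $D_{t-b}$ and at most $2k$ meet $D_{t+b}$. By Proposition~\ref{upper},
\begin{equation}\label{final}
g(D_t)\lesssim k/d(r/k).
\end{equation}

\textbf{Step 1.} \emph{With probability tending to one, $k\ge r^{\gamma/4}$ is impossible.} Fix $\alpha\in[\gamma/4,1]$ and consider first $k=r^{\alpha+o(1)}$. Put $x=1-\alpha$ and $\mu=\gamma\alpha/10$. Then
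\[
f(1-\mu)-\mu\ge f(1)-3\mu\ge f(x)+2\mu .
\]
Choose $y\in(f(x),f(x)+\mu/2)$ which $f$ takes at a single point. That point lies in $(x,1-\mu)$. Choose $x_0<x_1<1-\mu$ on either side of it, so close that $2x_0-x_1>x$. Put
\[
\tau=r^{-y},\qquad\rho_0=r^{x_0},\qquad\rho_1=r^{x_1},\qquad\lambda=r^{1-\mu}.
\]
Since $f(x_0)<y<f(x_1)$, Lemma~\ref{colour} applies.

Each of the $k$ walls crosses $D_t\setminus D_{t-b}$. By Lemma~\ref{pay}(2), the set $\Gamma\cap D_t$ therefore contains $\gtrsim kr^\mu=r^{1-x+\mu+o(1)}$ edge-disjoint paths of diameter at least $\lambda$ with ends in $B_{\tau/4}$. Such a path, if contained in $B_{\tau/2}$, has at least $c\lambda/\rho_1$ edges joining different colours. So the number of paths contained in $B_{\tau/2}$ is $\lesssim r^{1-2x_0+x_1+\mu}$, a vanishing fraction. By Lemma~\ref{pay}(1),
\[
g(D_t)\gtrsim kr^{\mu-y}\ge kr^{\mu/2-f(x)} ,
\]
which contradicts \eqref{final}.

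All the inequalities between exponents are strict. So the same parameters work whenever $\log k/\log r$ is in a neighbourhood of $\alpha$. Finitely many neighbourhoods cover $[\gamma/4,1]$, and the events used do not depend on the competitor.

\textbf{Step 2.} \emph{Few walls avoid a fixed edge.} If $k\le r^{\gamma/4}$, then \eqref{final} and Proposition~\ref{cap}(3) give $g(D_t)\le r^{-\gamma/2}$. By Lemma~\ref{pay}(2) with $\mu=\gamma/10$, the wall through $e$ meets $B_s$ on both sides of $e$ before leaving $D_t$, where $s=r^{-\gamma/2}$. By Lemma~\ref{pay}(1), an endpoint $v$ of $e$ then belongs to $B_{3s}$. But the growth from $o$ hits $v$ at rate $\cp(B_\cdot,\{v\})=\cp(\{v\},B_\cdot)\le4$. Hence $\P(v\in B_{3s})\le12r^{-\gamma/2}$.

So with probability tending to one every competitor agrees with $F$ at $e$. This proves Theorem~\ref{finite}. A ground state minimizes the energy in every box given its own boundary values. Therefore almost surely all ground states have the same $\sigma_x\sigma_y$ on every edge, which proves Theorem~\ref{main}. \qed

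\begin{Rem}[other laws and rates]
The exponential law is essential in Proposition~\ref{law}. We make no claim for other laws, including the Gaussian one. Because of the passage to a subsequence, the proof gives no rate in Theorem~\ref{finite}.
\end{Rem}

\end{document}
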